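\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand\C{\mathbb C}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbf E}
\newcommand\p{\mathfrak p}
\newcommand\g{\mathfrak g}
\newcommand\ca{\mathcal}
\newcommand\eps{\varepsilon}
\newcommand\U{\operatorname{U}}
\newcommand\tr{\operatorname{tr}}
\newcommand\hull{\operatorname{hull}}
\newcommand\Lap{\operatorname{Lap}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Hom{\operatorname{Hom}}
\renewcommand\Re{\operatorname{Re}}

\title{Momentum Polytopes in Randomized Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

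\begin{document}

\begin{abstract}
Let a product of unitary groups act linearly on a vector space $V$.  We
show that membership in the momentum polytope of $\P V$ can be decided,
without error, in expected polynomial time.  Within the same time bound
one can optimize a linear function over the polytope, or invert the
momentum map to any given number of digits.  In particular, asymptotic
positivity of Kronecker coefficients is in $\mathsf{ZPP}$.  The proof
rests on a Poincar\'e inequality for invariant functions which is
uniform over all convex invariant weights in the momentum map.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be a unitary representation of a compact connected Lie group.
The dominant values of the momentum map of $\P V$ form a convex polytope
$\Delta(\P V)$.  This is due to Atiyah \cite{At} and Guillemin and
Sternberg \cite{GS} for tori, and to Guillemin and Sternberg, Mumford
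\cite{Ne} and Kirwan \cite{Ki} in general.  Much of the later work has
been devoted to finding out what the polytope is.  Sjamaar \cite{Sj}
determined its tangent cones from infinitesimal data and calculated
$\Delta(\P V)$ for several families of representations, while noting
that his description is hard to use in practice.  Complete lists of
inequalities were given by Berenstein and Sjamaar \cite{BS}, Klyachko
\cite{Kl}, Ressayre \cite{Re} and Vergne and Walter \cite{VW1}.  See
\cite{BDR} for recent computations.

These lists can be exponentially long, so they do not tell us how to
decide efficiently whether a given point lies in $\Delta(\P V)$.  For a
torus this problem is linear programming.  It can also be solved in
polynomial time for Horn's problem \cite{KT} and for quivers \cite{VW2}.
In general it lies in $\mathsf{NP}\cap\mathsf{coNP}$ by a theorem of
B\"urgisser, Christandl, Mulmuley and Walter \cite{BCMW}, who raised the
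conjecture that it can be solved in polynomial time.  The principal open
case has been $V=\C^m\otimes\C^m\otimes\C^m$, whose polytope governs
Kronecker coefficients and the quantum marginal problem.  The scaling
algorithms of \cite{B1}, \cite{B2} and \cite{DSW} reach accuracy $\eps$
in time polynomial in $1/\eps$, whereas exact membership calls for an
exponentially small $\eps$.  The second-order method of \cite{B2} is
polynomial in $\log(1/\eps)$, but also in a parameter that is
exponentially large for tensors \cite{FR}.

The main result of this paper, Theorem \ref{t:main}, proves the
conjecture for products of unitary groups, provided the algorithm may
toss coins.  For every representation of such a group, membership in
$\Delta(\P V)$ is decided with certainty in expected polynomial time.
The point may lie on the walls of the Weyl chamber or on the boundary of
the polytope, and nothing is assumed about stabilizers.  We deduce this
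from Theorem \ref{t:min}, which holds for every compact connected group:
if $\chi$ is central, the quartic function $|\Phi-\chi|^2$ can be
minimized in time polynomial in $\log(1/\eps)$.  We do not know how to
dispense with randomness, or how to treat noncentral levels for groups
of other types.  The degrees of our polynomials are large, and we have
not tried to reduce them.

Scaling algorithms move within one orbit of the complexified group.  We
move through all of $V$, by simulated annealing for the measures
$e^{-\beta|\Phi-\chi|^2}dv$.  The models are the annealing method of
Kalai and Vempala \cite{KaV} and the Dikin walk of Kannan and Narayanan
\cite{KN}.  Our measures are not log-concave, and for exponentially
large $\beta$ they concentrate near thin, curved and possibly singular
sets.  Two results deal with this.  The first says that mass can be
transported along vector fields that are nearly Lipschitz on the orbits
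of the compact group.  The second produces, around any point, an
ellipsoid that is wide in all such directions and on which $\Phi$ is
nevertheless almost linear.  The proof of the first is a complex
version of Cabr\'e's contact-set proof of the isoperimetric inequality
\cite{Ca}.  It uses Berman's theorem on envelopes \cite{Be} and weighted
Monge--Amp\`ere measures as in \cite{BW}; envelopes were used for
uniform estimates of another kind in \cite{GL}.  The second is inspired
by an estimate of Kipnis and Varadhan \cite{KiV}.

Section \ref{s:prelim} fixes notation and states the results we quote.
Section \ref{s:poincare} contains the transport estimate, in the form of
a Poincar\'e inequality, and Section \ref{s:ellipsoid} the linear
algebra behind the ellipsoids.  In Section \ref{s:walk} we combine the
two into a rapidly mixing random walk.  The main theorems are proved in
Section \ref{s:main} and illustrated in Section \ref{s:examples}.

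\section{Preliminaries}\label{s:prelim}

Throughout, $C$ denotes an absolute constant, which may change from line
to line.

\subsection{Representations, momentum maps}\label{ss:rep}

Let $V$ be a Hermitian vector space of dimension $n$.  For an operator
$A$ we write $|A|$ for the Hilbert--Schmidt norm, $\|A\|$ for the
operator norm and $\Re A=(A+A^*)/2$.  Hermitian operators are ordered as
quadratic forms.

Let $K$ be a closed connected subgroup of $\U(V)$ \emph{containing the
unit scalars}, and let $G$ be its complexification, with Lie algebra
$\g$.  Let $\p=i\mathfrak k$, a space of Hermitian operators.  We define
the momentum map $\Phi\colon V\to\p$ by
$$
\tr(X\Phi(v))=\langle Xv,v\rangle\qquad(X\in\p).
$$
Thus $\Phi(v)$ is the orthogonal projection of $vv^*$ to $\p$.  Since
$\tr\Phi(v)=|v|^2$,
\begin{equation}\label{e:proper}
|v|^2/\sqrt n\le|\Phi(v)|\le|v|^2 .
\end{equation}
``Invariant'' means $K$-invariant, and invariant elements of $\p$ are
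called \emph{central}.

If $V$ is a unitary representation of
$U=\U(n_1)\times\dots\times\U(n_l)$, we write $\mu(v)$ for the tuple of
Hermitian matrices with $\sum_i\tr(X_i\mu_i(v))=\langle Xv,v\rangle$ for
all Hermitian tuples $X$.  The \emph{momentum polytope} $\Delta(\P V)$
consists of the tuples of decreasingly ordered spectra of the $\mu_i(v)$
for $|v|=1$.  (This differs from the convention of \cite{Sj} by the
involution $-w_0$.)

\subsection{Algorithms}

Running times refer to Turing machines with access to fair coins.
Rational numbers are written in binary.  The space $V$ is given by the
Gram matrix of a basis, and $K$ by the matrices of a basis of $\p$, all
with entries in $\mathbb Q(i)$.  A representation of $U$ is given by a
rational Gram matrix for a basis of weight vectors, together with the
rational matrices by which the matrix units of
$\bigoplus_i\mathfrak{gl}(n_i)$ act.  Every representation has such a
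description.  As in \cite{BCMW}, the length of the input is at least
$\dim V$.  The class $\mathsf{ZPP}$ consists of the decision problems
that can be solved without error in expected polynomial time.

\subsection{Envelopes, Duistermaat--Heckman measures}\label{ss:env}

Let $W=V\oplus\C$, with $K$ acting trivially on $\C$.  We regard
functions on $\P W$ as functions on $W-\{0\}$ that are constant on
complex lines, and evaluate derivatives at unit vectors $x=(v,x_0)$.  For
an invariant function $\varphi$ on $\P W$ put
$$
\omega_\varphi=i\partial\bar\partial(\log|x|^2+\varphi),\qquad
\tr(X\Phi_\varphi(x))=\langle Xv,v\rangle+\tfrac12d\varphi_x(Xx).
$$
Up to normalization, $\Phi_\varphi\colon\P W\to\p$ is the momentum map
of the closed form $\omega_\varphi$, and $\Phi_0(x)=\Phi(v)$.  For
smooth $\varphi$ the equivariant cohomology class of the pair
$(\omega_\varphi,\Phi_\varphi)$ is independent of $\varphi$.  Hence so
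is $\int e^{\tr(X\Phi_\varphi)}\omega_\varphi^n$ for every $X\in\p$; see
\cite{AB}.  A compactly supported signed measure is determined by its
Laplace transform, so
\begin{equation}\label{e:dh}
\int_{\P W}F(\Phi_\varphi)\,\omega_\varphi^n
=\int_{\P W}F(\Phi_0)\,\omega_0^n
\end{equation}
for all continuous $F$ on $\p$.  This extends to invariant $\varphi$ of
class $C^{1,1}$, since they are limits in $W^{2,p}$, $p>2n$, of smooth
invariant functions.

\begin{theorem}[Berman {\cite[Theorem 1.1 and \S3]{Be}}]\label{t:berman}
Let $u$ be a smooth function on $\P W$.  There is a largest function
$\varphi\le u$ such that $\log|x|^2+\varphi$ is plurisubharmonic, and it
is of class $C^{1,1}$.  On the contact set $D=\{\varphi=u\}$ we have
$\omega_u\ge0$, and $\omega_\varphi^n=1_D\,\omega_u^n$.
\end{theorem}

We call $\varphi$ the \emph{envelope} of $u$.  Clearly $d\varphi=du$ on
$D$, and if $u$ is invariant, so are $\varphi$ and $D$.

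\section{A Poincar\'e inequality}\label{s:poincare}

In this section we prove a quantitative counterpart of the connectedness
of the fibres of the momentum map, Theorem \ref{t:poincare}.  It bounds
the oscillation of an invariant function by its derivatives in a
restricted set of directions.  Let $\rho(r)=r\log(2+1/r)$ and
$\rho(0)=0$.  This function is increasing.

\begin{definition}
The set of \emph{admissible directions} at $v\in V$ is
$$
\ca A(v)=\{\,w\in V:|kw-w|\le\rho(|kv-v|)\text{ for all }k\in K\,\}.
$$
For a function $g$ we put $|dg|_v=\sup\{\,dg_v(w):w\in\ca A(v)\,\}$.
\end{definition}

\begin{example}
Let $K$ be the diagonal torus.  Up to logarithmic factors $\ca A(v)$ is
the polydisc $|w_j|\le|v_j|$.  In the variables $p_j=|v_j|^2$ this is
the condition $|dp_j|\lesssim p_j$ of interior-point methods for linear
programming.
\end{example}

\begin{theorem}\label{t:poincare}
Let $\Psi$ be any smooth convex invariant function on $\p$.  Let $\nu$
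be the probability measure on the unit ball of $V$ with density
proportional to $e^{-\Psi\circ\Phi}$.  Then for every invariant $C^1$
function $g$ on $V$,
$$
\int|g-\nu(g)|\,d\nu\le Cn^2\Bigl(\int|dg|_v^3\,d\nu(v)\Bigr)^{1/3}.
$$
\end{theorem}

Note that the constant depends on neither $K$ nor $\Psi$.  Admissible
directions will come from the following lemma, in which $N=n+1$.

\begin{lemma}\label{l:contact}
Let $\varphi_\pm$ be $C^1$ functions on $\P W$ such that
$F_\pm=\log|x|^2+\varphi_\pm$ are subharmonic on $W$ and
$\varphi_++\varphi_-\le0$.  If equality holds at two unit vectors $x$
and $x'$, then
$$
|\nabla F_+(x)-\nabla F_+(x')|\le CN^2\rho(|x-x'|).
$$
\end{lemma}

\begin{proof}
Let $p_t(y)=(4\pi t)^{-N}e^{-|y|^2/4t}$ be the heat kernel of the
Euclidean Laplacian $\Lap$ on $W$, and put
$h_t=\partial_t(p_t*F_+)=p_t*\Lap F_+$.  Here $\Lap F_+$ is a positive
measure.  We have $p_t*F_-\ge F_-$ and $F_+(x)+F_-(x)=0$.  So by
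Jensen's inequality
\begin{equation}\label{e:mass}
\int_0^th_s(x)\,ds\le p_t*(F_++F_-)(x)\le2\log(1+4Nt),
\end{equation}
and likewise at $x'$.

Put $a=1+1/N$.  Then $p_t(y)/p_{at}(y)=a^Ne^{-|y|^2/4t(N+1)}$.
Therefore
$$
|\nabla p_t|\le C\sqrt{N/t}\;p_{at},\qquad
\|\nabla^2p_t\|\le C(N/t)\,p_{at}.
$$
Moreover $p_{at}(y+z)\le Cp_{a^2t}(y)$ whenever $|z|^2\le t/N$, because
$|y|^2\le a|y+z|^2+(N+1)|z|^2$.  Let $r=|x-x'|>0$ and $T=Nr^2$.
Integrating these inequalities against $\Lap F_+$ gives
$$
|\nabla h_t(x)-\nabla h_t(x')|\le
\begin{cases}
C\sqrt{N/t}\,\bigl(h_{a^2t}(x)+h_{a^2t}(x')\bigr)&\text{for }t\le T,\\
C(Nr/t)\,h_{a^2t}(x)&\text{for }t\ge T.
\end{cases}
$$
From \eqref{e:mass} and an integration by parts we obtain, at both $x$
and $x'$,
$$
\int_0^Tt^{-1/2}h_{a^2t}\,dt\le CN\sqrt T,\qquad
\int_T^\infty t^{-1}h_{a^2t}\,dt\le CN\log\Bigl(2+\frac1{NT}\Bigr).
$$
Finally, $\nabla(p_t*F_+)\to0$ as $t\to\infty$, since $\nabla F_+$ is
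homogeneous of degree $-1$.  Hence
$\nabla F_+=-\int_0^\infty\nabla h_t\,dt$ at $x$ and $x'$, and the lemma
follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:poincare}]
The projection $x\mapsto v$ carries the uniform measure on the unit
sphere of $W$ to the uniform measure on the unit ball of $V$.  As $K$
contains the scalars, invariant functions of $v$ descend to $\P W$.  We
may therefore view $\nu$ as the probability measure on $\P W$
proportional to $e^{-\Psi(\Phi_0)}\omega_0^n$.  By duality it suffices
to bound $\int fg\,d\nu$ for smooth invariant functions $f$ on $\P W$
with $|f|\le1$ and $\nu(f)=0$.

Let $u$ be the solution of mean zero of the Poisson equation
$$
\tfrac14\bigl(\Lap u-\nabla(\Psi\circ\Phi_0)\cdot\nabla u\bigr)=f
$$
on $\P W$.  It is smooth and, being unique, invariant.  Write $w(x)$ for
the $V$-component of $\nabla u(x)$.  Integration by parts gives
\begin{equation}\label{e:parts}
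\int fg\,d\nu=-\frac14\int dg_v(w(x))\,d\nu .
\end{equation}

For $|t|\le1$ let $\varphi_t$ be the envelope of $tu$ and $D_t$ its
contact set.  On $D_t$ we have $\Phi_{\varphi_t}=\Phi_{tu}$.  Since
$\nabla(\Psi\circ\Phi)(v)=2\nabla\Psi(\Phi(v))\,v$, the convexity of
$\Psi$ yields
$$
\Psi(\Phi_{\varphi_t})\ge
\Psi(\Phi_0)+\tfrac t4\,\nabla(\Psi\circ\Phi_0)\cdot\nabla u
\qquad\text{on }D_t.
$$
The eigenvalues of $\omega_{tu}$ relative to $\omega_0$ are nonnegative
on $D_t$ and their sum is $n+\frac t4\Lap u$.  So
$\omega_{tu}^n\le e^{t\Lap u/4}\omega_0^n$ there.  Inserting both
inequalities into \eqref{e:dh}, with $F=e^{-\Psi}$, and using Theorem
\ref{t:berman} we find
$$
1\le\int_{D_t}e^{tf}\,d\nu .
$$
On the other hand $\int_{\P W}e^{tf}\,d\nu\le1+t^2$, because $\nu(f)=0$.
Hence the complement of $D_t$ has measure at most $et^2$.

Now let $0<t\le1$ and $x\in D_t\cap D_{-t}$.  This set is invariant, so
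Lemma \ref{l:contact} applies to $\varphi_{\pm t}$ at the points $x$ and
$kx$, for every $k\in K$.  At these points
$\nabla F_+(x)=2x+t\nabla u(x)$ and $\nabla F_+(kx)=k\nabla F_+(x)$.  As
$|kx-x|=|kv-v|$, we conclude that $w(x)\in(Cn^2/t)\,\ca A(v)$.

Let $\alpha(x)$ be the least number with $w(x)\in\alpha(x)\ca A(v)$.  We
have shown that $\nu(\alpha>Cn^2/t)\le2et^2$ for $0<t\le1$.  It follows
that $\|\alpha\|_{L^{3/2}(\nu)}\le Cn^2$.  Apply H\"older's inequality
to \eqref{e:parts}.
\end{proof}

\section{Ellipsoids}\label{s:ellipsoid}

In this section we introduce a class of positive operators whose
ellipsoids are wide in all admissible directions, and an operation that
shrinks such an ellipsoid without leaving the class.

For $a>0$ let $\ca G_a$ be the set of \emph{Hermitian} operators of the
form $a(1-A)$ with $A$ in $\hull K$, the convex hull of $K$.  These
operators are nonnegative.  The sets $\ca G_a$ are convex, increase with
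$a$ and satisfy $\ca G_a+\ca G_b\subset\ca G_{a+b}$.  Also
$1\in\ca G_1$, because $-1\in K$.

\begin{lemma}\label{l:wide}
If $\Gamma\in\ca G_a$ and $w\in\ca A(v)$, then
$$
\langle\Gamma w,w\rangle\le
\log^2(2+\sqrt a)\,\bigl(\langle\Gamma v,v\rangle+1\bigr).
$$
\end{lemma}

\begin{proof}
Write $A=\E k$ for a random element $k$ of $K$.  Then
$\langle\Gamma w,w\rangle=\frac a2\E|kw-w|^2$, and similarly for $v$.
Now use $\rho(r)^2\le\log^2(2+\sqrt a)(r^2+1/a)$.
\end{proof}

One can think of $-\Gamma$ as the generator of a symmetric random walk
on $K$.  We add a drift to this walk and sample it on many time scales.
Part (2) below is an operator form of the Kipnis--Varadhan estimate
\cite{KiV}.

\begin{proposition}\label{p:drift}
Let $\Gamma\in\ca G_a$ be positive definite, let $X\in\p$ and put
$L=\Gamma+iX$.  Let $m\ge0$ be an integer with $\|L\|^2\le2^m$, and put
\begin{equation}\label{e:prime}
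\Gamma'=\frac1{m+1}\sum_{s=1,2,4,\dots,2^m}\Re\bigl(sL(s+L)^{-1}\bigr).
\end{equation}
Then
\begin{enumerate}
\item $\Gamma'\in\ca G_{2^m}$ and $\|\Gamma'\|\le\|L\|$;
\item $\Gamma'\le\Gamma+X\Gamma^{-1}X$;
\item $\pm X\le2+(m+1)\Gamma'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $A_s=s(s+L)^{-1}$ and $L_s=LA_s=s(1-A_s)$.

(1) The set $\hull K$ is compact, convex and closed under products and
adjoints.  For $t\ge0$ it contains $e^{-t\Gamma}=e^{-ta}e^{taA}$ and
$e^{-itX}$.  By the Lie product formula it contains $e^{-tL}$, hence
also $A_s=\int_0^\infty se^{-st}e^{-tL}dt$ and $\Re A_s$.  Thus
$\Re L_s\in\ca G_s$ and $\|L_s\|\le\|L\|$.

(2) Fix $w\in V$ and put $u=A_sw$, $d=w-u$ and
$e_s=\Re\langle L_sw,w\rangle$.  Since $L_sw=sd=Lu$,
\begin{equation}\label{e:energy}
e_s=s|d|^2+\langle\Gamma u,u\rangle .
\end{equation}
From $(s+L)d=Lw$ we get
$s|d|^2+\langle\Gamma d,d\rangle=\Re\langle Lw,d\rangle$.  Substituting
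$u=w-d$ in \eqref{e:energy} and using this identity gives
\begin{align*}
e_s&=\langle\Gamma w,w\rangle+2\Re\langle iXw,d\rangle
-\langle\Gamma d,d\rangle-s|d|^2\\
&\le\langle\Gamma w,w\rangle+\langle\Gamma^{-1}Xw,Xw\rangle .
\end{align*}

(3) By \eqref{e:energy}, $s|(1-A_s)w|^2\le e_s$.  Replacing $X$ by $-X$
shows that $s|(1-A_s^*)w|^2\le e_s$ too.  Now
$L_{2s}-L_s=s(1-A_s)(1-A_{2s})$, so
$$
|\langle(L_{2s}-L_s)w,w\rangle|\le\tfrac12e_s+\tfrac14e_{2s}.
$$
For $s=1$ we have $|L_1w|^2\le e_1\le|L_1w||w|$, so $\|L_1\|\le1$.  For
$s=2^m$ we have $\|L-L_s\|=\|L^2A_s\|/s\le1$.  Summing over $s$ we
obtain
$|\langle Xw,w\rangle|\le|\langle Lw,w\rangle|\le2|w|^2+\sum_se_s$.
\end{proof}

\section{A random walk}\label{s:walk}

In this section $\chi$ is a central element of $\p$ with
$|\chi|\le1/(4\sqrt n)$, and $M\ge n$ is an integer larger than a
suitable absolute constant.  Put $h=|\Phi-\chi|^2$.  For
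$0\le\beta\le2^M$ let $\nu=\nu_\beta$ be the probability measure on $V$
with density proportional to
$$
\exp\bigl(-4M|v|^2-\beta h(v)\bigr).
$$
We construct a rapidly mixing walk with stationary measure $\nu$.

If $|v|\ge1$, then $|\Phi(v/2)|\ge|\chi|$ by \eqref{e:proper}, so
$h(v/2)\le h(v)$.  Comparing the densities at $v$ and $v/2$ gives
\begin{equation}\label{e:tail}
\nu(|v|>1)\le4^ne^{-3M}\le e^{-M}.
\end{equation}

\subsection{Observations}

A step of the walk consists in making noisy observations of $v$ and then
drawing a new point from the conditional law of $v$ given the
observations.  This is the pattern of the proximal sampler \cite{LST}
and of localization schemes \cite{CE}.  What matters here is how the
observations are chosen.  Put
$$
m=2M+4,\quad J=8M^2,\quad R=M^5,\quad\sigma=M^{-11},\quad\tau=2^{-M}.
$$
Let $\xi_0,\dots,\xi_J$ be independent Gaussian vectors in $V$ with
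density proportional to $e^{-|\xi|^2}$.  Start with $\Gamma_0=1$ and do
the following for $j=0,1,\dots,J$.  At stage $j$ we write
$\tilde X=\Gamma_j^{-1/2}X\Gamma_j^{-1/2}$.

\begin{enumerate}
\item[(a)] Observe $y_j=\Gamma_j^{1/2}v+\sigma\xi_j$.  Define a positive
definite quadratic form on $\p$ by $Q(X)=|\tilde Xy_j|^2+\tau^2|X|^2$.
\item[(b)] Draw $\theta_j$ uniformly from $[1,2]$.  Stop with
\emph{success} if
\begin{equation}\label{e:test}
|\tilde X|^2\le\theta_jR^2Q(X)\quad\text{for all }X\in\p.
\end{equation}
If this fails and $j=J$, stop with \emph{failure}.
\item[(c)] Draw $X_j$ uniformly from the unit sphere of the Euclidean
structure $Q(X)+R^{-2}|\tilde X|^2$ on $\p$.  Form $\Gamma_j'$ from
$\Gamma_j$ and $X_j$ by \eqref{e:prime}, and put
$\Gamma_{j+1}=\Gamma_j+\Gamma_j'/J$.
\end{enumerate}

Condition \eqref{e:test} says that near $v$ the quadratic part of $\Phi$
is dominated by its linear part, up to an exponentially small error.
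The random threshold serves only to make the test insensitive to
rounding.  Let $T$ be the last stage.  The \emph{record} $\omega$
consists of all the $y_j$, $\theta_j$ and $X_j$.  It determines $T$ and
the operators $1=\Gamma_0\le\dots\le\Gamma_T$.

\begin{proposition}\label{p:observe}
Fix $v\in V$.
\begin{enumerate}
\item For all $j$ we have $\|\Gamma_j\|\le2^{M+2}$ and
$\Gamma_j\in\ca G_{1+2^m}$;
\item $\E\langle\Gamma_Tv,v\rangle\le e(|v|^2+4)$;
\item the probability of failure is at most $e^{-M^2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By construction $|X_j|\le2^M$, $|\tilde X_jy_j|\le1$ and
$|\tilde X_j|\le R$.

(1) By induction, Proposition \ref{p:drift}(1) gives
$$
\|\Gamma_j\|+2^M\le(1+1/J)^j(1+2^M)\le2^{M+2}
$$
and $\Gamma_j\in\ca G_{1+2^mj/J}$.  In particular the hypothesis
$\|L\|^2\le2^m$ holds at every stage.

(2) We have $\Gamma_j^{-1/2}X_jv=\tilde X_j(y_j-\sigma\xi_j)$.  So
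Proposition \ref{p:drift}(2) gives
$$
\langle\Gamma_{j+1}v,v\rangle\le
(1+1/J)\langle\Gamma_jv,v\rangle+(1+\sigma R|\xi_j|)^2/J.
$$
Iterate, and note that $\E(1+\sigma R|\xi_j|)^2\le2+2\sigma^2R^2n\le4$.

(3) Suppose \eqref{e:test} fails.  Then the largest eigenvalue of the
form $|\tilde X|^2$ relative to the Euclidean structure in (c) is at
least $R^2/2$.  A given coordinate of a uniform unit vector in dimension
$d$ has absolute value at least $1/(2\sqrt d)$ with probability at least
$\frac12$.  Here $d\le n^2$.  So with conditional probability at least
$\frac12$,
$$
\|\tilde X_j\|\ge|\tilde X_j|/\sqrt n\ge R/(3n^{3/2})\ge2+(m+1)J.
$$
In that event Proposition \ref{p:drift}(3) shows that
$\Gamma_j^{-1/2}\Gamma_j'\Gamma_j^{-1/2}$ has an eigenvalue $\ge J$,
whence $\det\Gamma_{j+1}\ge2\det\Gamma_j$.  By (1) the determinant can
double at most $n(M+2)\le J/4$ times.  Hoeffding's inequality therefore
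bounds the probability of failure by $e^{-J/8}$.
\end{proof}

\subsection{Mixing}

The point $v$ enters the procedure only through (a).  Hence, with
respect to a measure independent of $v$, the law of the record has
density
\begin{equation}\label{e:likelihood}
p(\omega\mid v)=
\exp\Bigl(-\sigma^{-2}\sum_{j\le T}|y_j-\Gamma_j^{1/2}v|^2\Bigr).
\end{equation}
Give $v$ the law $\nu$.  Its conditional law given the record is
$\nu_\omega\propto p(\omega\mid v)\,\nu$.  Define a Markov operator $P$
by
$$
Pf(v)=\E[\,\nu_\omega(f)\mid v\,].
$$
It is the composite of a conditional expectation and its adjoint.  So it
preserves $\nu$ and satisfies $0\le P\le1$ on $L^2(\nu)$, and
$$
\ca E(f):=\langle f,f-Pf\rangle_{L^2(\nu)}
=\E\bigl(\nu_\omega(f)-f(v)\bigr)^2 .
$$
The procedure (a)--(c) is $K$-equivariant in law and $\nu$ is invariant,
so $P$ preserves invariant functions.

\begin{proposition}\label{p:mix}
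If $f$ is measurable and invariant and $|f|\le1$, then for $t\ge1$
$$
\Var_\nu(P^tf)\le CM^{15}t^{-1/3}+4e^{-M}.
$$
\end{proposition}

\begin{proof}
Let $|v|\le1$ and $w\in\ca A(v)$.  The derivative of
$\log p(\omega\mid v)$ in the direction $w$ is
$$
S=\frac2\sigma\sum_{j\le T}\Re\langle\xi_j,\Gamma_j^{1/2}w\rangle .
$$
Both $\Gamma_j$ and the event $j\le T$ are determined before $\xi_j$ is
drawn, so the terms are martingale differences.  Thus $\E[S\mid v]=0$
and, by Lemma \ref{l:wide} and Proposition \ref{p:observe},
$$
\E[S^2\mid v]\le2\sigma^{-2}(J+1)\,
\E[\langle\Gamma_Tw,w\rangle\mid v]\le CM^{26}.
$$
Put $g=Pf$.  Since the $\Gamma_j$ are bounded we may differentiate under
the integral sign.  We find that $g$ is $C^1$ and that
$dg_v(w)=\E[(\nu_\omega(f)-f(v))S\mid v]$.  Consequently
$$
|dg|_v\le CM^{13}s(v),\qquad\text{where }
s(v)^2=\E[(\nu_\omega(f)-f(v))^2\mid v].
$$
Note that $s\le2$ and $\nu(s^2)=\ca E(f)\le1$.  Let $\nu'$ be the
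normalized restriction of $\nu$ to the unit ball.  Theorem
\ref{t:poincare}, with $\Psi(X)=4M\tr X+\beta|X-\chi|^2$, gives
$$
\int|g-\nu'(g)|\,d\nu'\le CM^{15}\ca E(f)^{1/3}.
$$
Now $\Var_\nu f=\ca E(f)+\int(f-\nu(f))(g-\nu'(g))\,d\nu$.  So by
\eqref{e:tail}
\begin{equation}\label{e:weak}
\Var_\nu f\le CM^{15}\ca E(f)^{1/3}+4e^{-M},
\end{equation}
a weak Poincar\'e inequality of the kind studied in \cite{RW}.

Since $1-P\le1-P^2$, we have $\sum_{i\ge0}\ca E(P^if)\le1$.  Hence
$\ca E(P^if)\le1/t$ for some $i<t$.  Apply \eqref{e:weak} to $P^if$ and
use $\Var_\nu(P^tf)\le\Var_\nu(P^if)$.
\end{proof}

\subsection{Taking a step}

It remains to draw a point from $\nu_\omega$.  Let $\ca B$ be the event
that $|v|\le1$ and $|\xi_j|\le M$ for all $j\le T$.  Its complement has
probability at most $e^{-M}+(J+1)2^ne^{-M^2/2}\le2e^{-M}$.  Call a
record \emph{good} if it ends in success and the conditional probability
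of $\ca B$ given the record is at least $1-e^{-M/2}$.  By Markov's
inequality the record is good with probability at least $1-3e^{-M/2}$.

Suppose $\omega$ is good.  Write $\Gamma=\Gamma_T$ and $y=y_T$, and take
$\tilde X$ and $Q$ from stage $T$.  Use $z=\Gamma^{1/2}v-y$ as a
coordinate on $V$ and put $r=2\sigma M$.  On $\ca B$ we have
$|z|\le r/2$.

We first straighten the momentum map.  Polarize $Q$ and define
$Y(z)\in\p$ and $b(z)\in V$ by
$$
Q(Y(z),X)=\langle\tilde Xz,z\rangle\quad\text{for all }X\in\p,\qquad
b(z)=\tfrac12\widetilde{Y(z)}\,y .
$$
Taking $X=Y(z)$ and using \eqref{e:test} we get
$Q(Y(z))^{1/2}\le2R|z|^2$.  As $b$ is a real quadratic map, this implies
\begin{equation}\label{e:b}
|b(z)|\le R|z|^2,\qquad\|db_z\|\le2R|z|,\qquad\tau|Y(z)|\le2R|z|^2 .
\end{equation}
Put $\zeta=z+b(z)$.  For $X\in\p$,
$$
\tr(X\Phi(v))=\langle\tilde X(y+z),y+z\rangle
=\langle\tilde Xy,y\rangle+2\Re\langle\tilde Xy,\zeta\rangle
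+\tau^2\tr(XY(z)).
$$
That is, $\Phi(v)=\ell(\zeta)+\tau^2Y(z)$ for an affine map $\ell$.

Let $B_s$ be the ball of radius $s$ about the origin.  Since
$Rr=2M^{-5}$, for each $\zeta\in B_{3r}$ the map $z\mapsto\zeta-b(z)$ is
a contraction of $B_{4r}$.  So $\zeta$ is a coordinate, with range
$B_{3r}$, on a subset $\ca U$ of $\{|z|\le4r\}$.  On $\ca B$ we are in
$\ca U$ and $|\zeta|\le r$.

The density of $\nu_\omega$ is proportional to $e^{-\beta h(v)-q(z)}$,
where
$$
q(z)=4M|v|^2+\sigma^{-2}\sum_{j\le T}|y_j-\Gamma_j^{1/2}v|^2,\qquad
v=\Gamma^{-1/2}(y+z).
$$
Let $\gamma$ be the Gaussian probability measure with density
proportional to $e^{-E(\zeta)}$, where
$E(\zeta)=\beta|\ell(\zeta)-\chi|^2+q(\zeta)$.  On $\ca U$, in the
coordinate $\zeta$, the measure $\nu_\omega$ is proportional to
$\kappa\gamma$, with
$$
\kappa(\zeta)=e^{E(\zeta)-\beta h(v)-q(z)}\big/\det(1+db_z).
$$

\begin{lemma}\label{l:gauss}
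If $\omega$ is good, then $\frac12\le\kappa\le2$ on $B_{3r}$, and
$\gamma(B_{3r})\ge\frac12$.
\end{lemma}

\begin{proof}
Because $1\le\Gamma_j\le\Gamma$, the function $\sqrt q$ has Lipschitz
constant at most $CM/\sigma$.  Because $\ca B$ has positive conditional
probability, there is a point of $\{|z|\le r/2\}$ where $|v|\le1$ and
$\sqrt q\le CM^2$.  Hence $|v|\le2$ and $\sqrt q\le CM^2$ whenever
$|z|\le4r$.  By \eqref{e:b} and $\beta\tau\le1$, on $\ca U$ we have
\begin{gather*}
|q(z)-q(\zeta)|\le CM^2\cdot(M/\sigma)\cdot Rr^2\le C/M,\\
\beta\bigl|h(v)-|\ell(\zeta)-\chi|^2\bigr|\le CRr^2,\qquad
|\log\det(1+db_z)|\le CnRr .
\end{gather*}
Thus $|\log\kappa|\le C/M$, which proves the first assertion.

The part of $\ca U$ where $|\zeta|\le r$ has $\nu_\omega$-measure at
least $\frac12$.  So $\gamma(B_{3r})\le8\gamma(B_r)$.  Let $a$ be the
mean of $\gamma$.  The term $j=T$ in $q$ shows that
$E(\zeta)-E(a)\ge|\zeta-a|^2/\sigma^2$.  Suppose $|a|>2r$ and put
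$t=r/|a|$.  The map $\zeta\mapsto\zeta+t(a-\zeta)$ sends $B_r$ into
$B_{2r}$ and has Jacobian at least $4^{-n}$.  On $B_r$ it lowers $E$ by
at least $t|a|^2/4\sigma^2\ge2M^2$.  Therefore
$\gamma(B_{2r})\ge4^{-n}e^{2M^2}\gamma(B_r)$, a contradiction.  So
$|a|\le2r$.  Since $\int|\zeta-a|^2d\gamma\le n\sigma^2\le r^2/2$, the
second assertion follows.
\end{proof}

A step is now carried out as follows.  Produce a record.  Draw $\zeta$
from $\gamma$, and if $|\zeta|\le3r$, accept it with probability
$\kappa(\zeta)/2$.  Make up to $8M$ such trials and move to the point of
$\ca U$ corresponding to the first accepted $\zeta$.  Call the step
\emph{regular} if the record is good and some trial is accepted.  Let
$\hat P$ be the sub-Markov operator obtained by killing the walk at its
first irregular step.  It preserves invariant functions.

\begin{corollary}\label{c:mix}
Let $t=M^{69}$.  If $f$ is measurable and invariant and $|f|\le1$, then
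$\int|\hat P^tf-\nu(f)|\,d\nu\le CM^{-4}$.
\end{corollary}

\begin{proof}
For a good record each trial is accepted with probability at least
$\frac18$, by Lemma \ref{l:gauss}.  The accepted point has the law
$\nu_\omega$ conditioned on $\ca U$, and
$\nu_\omega(\ca U)\ge1-e^{-M/2}$.  Hence
$\|(P-\hat P)g\|_{L^1(\nu)}\le Ce^{-M/2}$ whenever $|g|\le1$.  Writing
$P^t-\hat P^t=\sum_{i<t}P^i(P-\hat P)\hat P^{t-1-i}$ we get
$\|P^tf-\hat P^tf\|_{L^1(\nu)}\le Cte^{-M/2}$.  Now use Proposition
\ref{p:mix}.
\end{proof}

\section{Annealing and momentum polytopes}\label{s:main}

In this section we first use the walk to minimize $|\Phi-\chi|^2$.  We
then reduce arbitrary levels for unitary groups to central ones and
derive the main result, Theorem \ref{t:main}.

\begin{theorem}\label{t:min}
There is a randomized algorithm with the following property.  Its input
is a closed connected group $K\subset\U(V)$ containing the scalars, a
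central $\chi\in\p$ with entries in $\mathbb Q(i)$, and a rational
$\eps\in(0,1)$.  It runs in time polynomial in $\log(1/\eps)$ and the
length of the input.  With probability at least $\frac12$ it returns a
vector $v$ such that
$$
|\Phi(v)-\chi|^2\le\min_V|\Phi-\chi|^2+\eps .
$$
\end{theorem}

\begin{proof}
After rescaling $\chi$ and $\eps$ we may assume
$|\chi|\le1/(4\sqrt n)$.  Choose $M$ as in Section \ref{s:walk}, of size
$O(n+\log(1/\eps))$, with $3M^22^{-M}\le\eps/2$.

\emph{Part 1: comparison of temperatures.}  Let $h$ attain its minimum
$h_*$ at $v_*$.  Minimality along the ray through $v_*$ gives
$|\Phi(v_*)|\le|\chi|$, so $|v_*|\le\frac12$.  On the unit ball
$|\nabla h|\le5$.  So $\beta(h-h_*)\le5$ on the ball of radius $2^{-M}$
about $v_*$, whose $\nu_0$-measure is at least $e^{-4M}4^{-nM}$.  It
follows that $\int e^{-\beta(h-h_*)}d\nu_0\ge e^{-2M^2}$, and hence
\begin{equation}\label{e:level}
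\nu_\beta\bigl(\beta(h-h_*)\ge3M^2\bigr)\le e^{-M^2}.
\end{equation}
Put $\beta_0=0$, $\beta_1=1$ and
$\beta_{i+1}=\min\{(1+M^{-2})\beta_i,2^M\}$ for $i\ge1$.  Then
$\beta_I=2^M$ for some $I\le CM^3$.  The density of $\nu_{\beta_i}$ with
respect to $\nu_{\beta_{i+1}}$ is at most
$e^{(\beta_{i+1}-\beta_i)(h-h_*)}$.  This is at most $e^3$ outside a set
of $\nu_{\beta_i}$-measure at most $e^{-M}$, by \eqref{e:tail} if $i=0$
and by \eqref{e:level} if $i\ge1$.

\emph{Part 2: the algorithm.}  Draw $v$ from the Gaussian measure
$\nu_0$.  For $i=1,\dots,I$ take $t=M^{69}$ steps of the walk with
$\beta=\beta_i$, whose operator we call $\hat P_i$.  By Part 1 and
Corollary \ref{c:mix},
$$
|\nu_{\beta_{i-1}}(\hat P_i^tf)-\nu_{\beta_i}(f)|\le CM^{-4}
$$
for invariant $f$ with $|f|\le1$.  This class of functions is preserved
by each $\hat P_i$, so the errors add:
$$
|\nu_0(\hat P_1^t\cdots\hat P_I^tf)-\nu_{\beta_I}(f)|\le C/M.
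$$
Take for $f$ the indicator of $\{h\le h_*+\eps/2\}$ and use
\eqref{e:level}.  We conclude that with probability at least $1-C/M$ all
steps are regular and the final point satisfies $h\le h_*+\eps/2$.

\emph{Part 3: finite precision.}  Orthonormal bases of $V$ and $\p$ can
be computed to any polynomial number of bits in polynomial time.  The
same goes for samples of uniform and Gaussian variables, apart from
events of exponentially small probability.  Outside such an event, too,
all standard Gaussian vectors that are drawn have length between
$2^{-M}$ and $2^M$.  We produce $X_j$ by normalizing one of them.

A run in which all steps are regular then consists of $M^{O(1)}$
operations of the following kinds: sums, products, inverses, square
roots, determinants and largest eigenvalues of matrices; the exponential
of a bounded number; and the inversion of $z\mapsto z+b(z)$ by a
contraction of ratio at most $\frac12$.  Square roots and eigenvalues
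are taken only of positive definite matrices.  All operands have norm at
most $2^{M^{O(1)}}$.  So do the inverses of the matrices that are
inverted or whose roots are taken, because $\Re L=\Gamma_j\ge1$,
$Q(X)\ge\tau^2|X|^2$, and the quadratic part of $E$ is at least
$|\zeta|^2$.  Each operation can thus be performed in polynomial time
and magnifies small errors by at most $2^{M^{O(1)}}$.  The same is
therefore true of the whole run, as long as the same branches are taken.

The branches are the test \eqref{e:test}, the test $|\zeta|\le3r$ and
the acceptance test.  Each compares a number with a fresh random
variable whose density is at most $2^{M^{O(1)}}$.  With probability
$1-C/M$ all of them are decided with a margin $2^{-M^{O(1)}}$.  A
computation with polynomially many bits then follows the exact run and
ends at a point where $h\le h_*+\eps$.  On the remaining runs we stop
the machine when it exceeds its time bound.
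\end{proof}

Now let $V$ be a representation of $U=\U(n_1)\times\dots\times\U(n_l)$
and let $\lambda$ be dominant, that is, a tuple of weakly decreasing
vectors.  We use a standard device from the theory of quivers (cf.\
\cite{CG}).  For each factor $\U(d)$ of $U$ add the groups
$\U(1),\dots,\U(d-1)$ to $U$, and add the spaces
$\Hom(\C^j,\C^{j+1})$, $1\le j<d$, to $V$, with the natural actions.
Add one more circle, acting by scalars on $V$ alone.  Call the result
$(\hat U,\hat V)$.  The centres of the new factors rescale all the
summands independently, so the image of $\hat U$ in $\U(\hat V)$
contains the scalars.

Let $(\lambda_1,\dots,\lambda_d)$ and $\mu_i$ be the components of
$\lambda$ and $\mu$ belonging to a factor $\U(d)$.  Write
$A_j\in\Hom(\C^j,\C^{j+1})$ and $A_0=0$.  Consider, for all factors, the
equations
\begin{equation}\label{e:chain}
\begin{gathered}
|v|^2=1,\qquad\mu_i(v)+A_{d-1}A_{d-1}^*=\lambda_1,\\
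A_{j-1}A_{j-1}^*-A_j^*A_j=\lambda_{d-j+1}-\lambda_{d-j}\qquad(1\le j<d).
\end{gathered}
\end{equation}
They say that the momentum map of $\hat V$ takes a central value
$c(\lambda)$, which is an affine function of $\lambda$.

\begin{lemma}\label{l:chain}
The system \eqref{e:chain} has a solution if and only if
$\lambda\in\Delta(\P V)$.  If each equation holds to within $\delta$ in
operator norm, then the ordered eigenvalues of $\mu_i(v)$ are within
$d\delta$ of $\lambda_1,\dots,\lambda_d$.
\end{lemma}

\begin{proof}
The spectrum of $A_jA_j^*$ is that of $A_j^*A_j$ with one zero added.
By induction, for a solution it consists of the numbers
$\lambda_{d-j}-\lambda_a$ with $d-j\le a\le d$.  So $\mu_i(v)$ has
spectrum $\lambda_1,\dots,\lambda_d$.  The same induction with Weyl's
perturbation inequality gives the approximate statement.  Conversely,
since $\lambda$ is dominant, the equations in the second line can be
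solved for $A_1,A_2,\dots$ in turn.  If $|v|=1$ and $\mu_i(v)$ has the
right spectrum, multiplying $A_{d-1}$ on the left by a suitable unitary
matrix gives the remaining equation.
\end{proof}

\begin{theorem}\label{t:main}
Let the input be a representation $V$ of a product of unitary groups.
Each of the following tasks can be performed without error in expected
polynomial time:
\begin{enumerate}
\item given a rational $\lambda$, decide whether
$\lambda\in\Delta(\P V)$, and if it is not, find a hyperplane separating
$\lambda$ from $\Delta(\P V)$;
\item given a rational $\lambda\in\Delta(\P V)$ and an integer $b$ in
unary, find $v\ne0$ such that the ordered spectra of $\mu(v/|v|)$ are
within $2^{-b}$ of $\lambda$;
\item given a rational linear function, find a point of $\Delta(\P V)$
where it attains its maximum.
\end{enumerate}
In particular, the membership problem for $\Delta(\P V)$ is in
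$\mathsf{ZPP}$.
\end{theorem}

\begin{proof}
(1) We may assume that $\lambda$ is dominant and that $c(\lambda)$
vanishes on the kernel of the infinitesimal action of $\hat U$, since
otherwise we have a violated linear condition.  Let $K$ be the image of
$\hat U$ in $\U(\hat V)$, with momentum map $\Phi$.  The level
$c(\lambda)$ corresponds to a rational central $\chi\in\p$.  By Lemma
\ref{l:chain} we must decide whether $\chi\in\Phi(\hat V)$.  We do so by
computing the point of the momentum cone nearest to $\chi$.  Its
properties go back to \cite{Ne}, and the certificate it yields is of the
type found in \cite{Re} and \cite{VW1}.

Identify $\p$ with the Hermitian part of the ideal complementary to the
kernel.  Each $X\in\p$ is then a tuple of Hermitian matrices, and its
dominant diagonal conjugate $X^+$ is obtained by computing eigenvalues.
The points $\Phi(v)^+$ form a closed convex cone
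\cite[Theorem 4.9]{Sj}.  Let $\chi+H$ be its point nearest to $\chi$.
By convexity and the centrality of $\chi$,
\begin{equation}\label{e:nearest}
|\Phi(v)^+-\chi-H|^2\le|\Phi(v)-\chi|^2-|H|^2\qquad(v\in\hat V).
\end{equation}
Choose $v_*$ with $\Phi(v_*)=\chi+H$.  It minimizes $|\Phi-\chi|^2$,
whose gradient at $v_*$ is $4Hv_*$, so $Hv_*=0$.  The diagonal element
$\chi+H$ lies in the span of the weights occurring in $v_*$, and $H$ is
orthogonal to these weights.  Hence $-H$ is the projection of $\chi$ to
the orthogonal complement of their span.  In particular
$\tr(H\chi)=-|H|^2$.  Moreover, by Cramer's rule there is a computable
number $p$, polynomial in the length of the input, such that the
coordinates of $H$ are rational with denominators at most $2^p$, and
such that $H=0$ or $|H|\ge2^{-p}$.

Run the algorithm of Theorem \ref{t:min}, with $\log(1/\eps)$ a
sufficiently large polynomial.  If its output satisfies
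$|\Phi(v)-\chi|<2^{-p}$, which can be checked exactly, answer yes.  This
answer is always correct, and if $H=0$ it is given with probability at
least $\frac12$.

Otherwise round $\Phi(v)^+-\chi$ by continued fractions.  By
\eqref{e:nearest} the result $H'$ is equal to $H$ whenever the algorithm
has succeeded.  Let $V_+\subset\hat V$ be the sum of the weight spaces
on which $H'\ge0$.  Choose $x\in V_+$ with independent coordinates,
uniform in $\{1,\dots,2\dim\hat V\}$.  Answer no if $H'\in\p$ and
\begin{equation}\label{e:cert}
\tr(H'\chi)<0,\qquad\g x+V_+=\hat V.
\end{equation}

This answer is also always correct.  Indeed, \eqref{e:cert} makes the
morphism $G\times V_+\to\hat V$ dominant, so $GV_+$ is dense.  As $V_+$
is stable under a parabolic subgroup, $GV_+=KV_+$ is closed.  Hence
$KV_+=\hat V$.  So every central value $\chi'$ of $\Phi$ is attained on
$V_+$ and satisfies $\tr(H'\chi')\ge0$.  This is the separating
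inequality.

Suppose that $H'=H\ne0$.  If $w\perp\g v_*$, then
$\Phi(v_*+sw)=\Phi(v_*)+s^2\Phi(w)$ for real $s$, so the minimality of
$v_*$ gives $\langle Hw,w\rangle\ge0$.  Thus no nonzero vector is
orthogonal to both $\g v_*$ and $V_+$, and \eqref{e:cert} holds for
$x=v_*\in V_+$.  The second condition in \eqref{e:cert} is the
nonvanishing of some minor, of degree at most $\dim\hat V$ in $x$.  By
the Schwartz--Zippel lemma it holds for our random $x$ with probability
at least $\frac12$.  Each round therefore produces an answer with
probability at least $\frac14$.  Repeat until it does.

(2) Here $\min|\Phi-\chi|=0$.  Repeat the algorithm of Theorem
\ref{t:min} until the equations \eqref{e:chain} hold to a sufficiently
large polynomial number of bits, and apply Lemma \ref{l:chain}.

(3) If $KV_+=\hat V$, then $\tr(H''\chi')\ge0$ for every central value
$\chi'$ and every diagonal $H''$ that is nonnegative on $V_+$.  These
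$H''$ form a polyhedral cone cut out by weights.  It has generators
whose length is polynomial in that of the description of $V$.  So the
proof of (1) shows that $\Delta(\P V)$ is defined by inequalities of
polynomial length.  For such polyhedra exact linear optimization reduces
in polynomial time to separation \cite[Theorem 6.4.9]{GLS}.
\end{proof}

\section{Examples}\label{s:examples}

\subsection{Kronecker coefficients}

Let $\U(m)^3$ act on $V=\C^m\otimes\C^m\otimes\C^m$, and let $\lambda$,
$\lambda'$, $\lambda''$ be partitions of $k$ with at most $m$ parts.  By
Mumford's theorem \cite{Ne}, the point $(\lambda,\lambda',\lambda'')/k$
lies in $\Delta(\P V)$ if and only if the Kronecker coefficient
$g(l\lambda,l\lambda',l\lambda'')$ is positive for some $l\ge1$; see
\cite{BCMW}.  Since $\dim V=m^3$ is polynomial in the number of parts,
we obtain the following result.

\begin{corollary}
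Given three partitions with parts written in binary, the problem of
deciding whether $g(l\lambda,l\lambda',l\lambda'')>0$ for some $l\ge1$
is in $\mathsf{ZPP}$.\qed
\end{corollary}

By contrast, deciding positivity for $l=1$ is $\mathsf{NP}$-hard
\cite{IMW}.

\subsection{Quantum marginals}

For $V=\C^{n_1}\otimes\dots\otimes\C^{n_l}$ the matrices $\mu_i(v)$ are
the reduced density matrices of the pure state $v$.  For
$V=\bigwedge^l\C^m$ and $V=S^l\C^m$ the matrix $\mu(v)$ is the one-body
density matrix of $l$ fermions or bosons \cite{Kl}.

\begin{corollary}
In each of these cases one can decide whether given rational spectra
come from a pure state, and if so construct a state that matches them to
$b$ bits.  The expected time is polynomial in $\dim V$, $b$ and the
length of the spectra.  For a fixed number of particles it is polynomial
in $b$ and the length of the spectra alone.\qed
\end{corollary}

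\subsection{Other groups}

Let $V$ be a representation of any compact connected group, given in a
basis of weight vectors.  Adjoin the scalars and consider the central
level which is $0$ on the original group and $1$ on the new circle.  By
the Kempf--Ness theorem it is attained if and only if there is a
nonconstant invariant polynomial on $V$.  The bound $|H|\ge2^{-p}$ in
the proof of Theorem \ref{t:main} does not depend on the type of the
group.  So Theorem \ref{t:min} tests for the existence of invariants in
randomized polynomial time, with no false positives.  For noncentral
levels we have no substitute for Lemma \ref{l:chain} outside type~A.

\end{document}
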